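\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{algorithm}{Algorithm}
\theoremstyle{definition}
\newtheorem{remark}{Comment}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\En}{\mathbb E_n}
\newcommand{\M}{\mathbb M}
\newcommand{\U}{\mathbb U}
\renewcommand{\hat}{\widehat}

\begin{document}

\title[Exact pivotal theory]{Conditional Quantile Processes with Any Number of Regressors: An Exact Pivotal Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The theory of quantile regression (QR) with series terms or many regressors starts from the fact that the score at the true quantile function is pivotal. It reaches the estimated function through maximal inequalities, at the price of restrictions on the dimension. We replace this step by an identity. For every regression estimator defined by a convex program, the leave-one-out residual signs satisfy exactly the exponential identity that would hold if the fit came from independent data. The outcome must be continuous, but there is no condition on dimension, smoothness, specification or stability. It follows that the sample has a strong Markov property at the fitted surface, and that the score at the fit obeys Bernstein's inequality and a central limit theorem with no complexity term. After an observable correction, the pivotal coupling holds in the probability scale if and only if the estimator is consistent.

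We apply these results to linear functionals. We obtain simultaneous bands for the error of a fitted quantile process, valid after data-driven choice of the estimator. When the score of a regressor is known, we obtain root-$n$ inference on average structural derivatives from a single convex fit, in any dimension and without sparsity.
\end{abstract}

\section{Introduction}

Quantile regression describes how covariates $X$ move the whole distribution of an outcome $Y=Q(U,X)$, where $U$ is a uniform rank independent of $X$. In applications $Q(u,\cdot)$ is fitted with many regressors or series terms $Z(x)\in\R^m$, often with a penalty or a shape constraint. Inference rests on one fact: the indicators $1\{Y_i\le Q(u,X_i)\}$ are independent Bernoulli variables, so the score at the truth is pivotal. The difficulty is that the score is evaluated at an estimate $\hat Q$ computed from the same observations.

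The usual remedy is to bound the score uniformly over every function that $\hat Q$ might be. In this way Belloni, Chernozhukov, Chetverikov and Fern\'andez-Val \cite{BCCF} couple the QR-series process with a pivotal process, assuming $m^3\zeta_m^2=o(n^{1-\varepsilon})$, where $\zeta_m=\sup_x\|Z(x)\|$. The uniform bound is the binding step in their argument. It is of no use when $m$ is comparable to $n$, and it has to be redone for each new penalty or constraint.

In this paper we show that, for convex estimators, the effect of reusing the data can be computed exactly. The simplest case is the following. Take any $N$ data points in general position and toss a fair coin for each to decide whether it is used for fitting. Fit any convex regression. Count the training points below the fit and the held-out points above it, classifying an interpolated point by the fit that omits it. \emph{The total is exactly Binomial$(N,1/2)$}, whatever the data, the regressors and the penalty.

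The first set of results develops this into a general theory. Let $B_i$ indicate that $Y_i$ lies below the fit that omits observation $i$. Theorem \ref{thm:id} states that the $B_i$ satisfy the exponential identity of a predictable sequence, although each depends on all the other observations. Theorem \ref{thm:splice} gives a strong Markov property: the part of a Poisson sample below the fit, completed by fresh data above it, is again a Poisson sample. Hence the empirical process at the fit is dominated, in every norm, by an empirical process that involves no fitting. Theorem \ref{thm:mom} derives an isometry, Bernstein's inequality and a central limit theorem. Theorem \ref{thm:piv} returns to the pivotal coupling. For a weight $v$, its remainder $r$ satisfies, under Poisson sampling,
\[
\E r^2=\E\int v(x)^2\,\big|F(\hat Q(x)|x)-u\big|\,dP(x),
\]
where $F$ is the conditional distribution function. This is an equality, and the dimension does not appear in it.

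The second set of results concerns linear functionals. We construct simultaneous bands, over quantile indices and weights, for the error of the fit in the probability scale. They need no density, Jacobian or undersmoothing. We then pass to the QR-series coefficients, where only the deterministic curvature of $F$ remains as a source of dimension restrictions. Finally, Theorem \ref{thm:der} treats average derivatives when the score of the regressor of interest is known, as with a randomized price or a Gaussian design. There the curvature term disappears too, and inference is valid for any number of regressors and any convex penalty.

Growing-dimension theory for QR was developed by He and Shao \cite{HS}, and for the whole process in \cite{BCCF} and by Chao, Volgushev and Cheng \cite{CVC}. Cattaneo, Feng and Shigida \cite{CFS} obtain much weaker conditions for local bases. Outside such structure, data reuse is commonly handled by cross-fitting \cite{DML} or by stability conditions \cite{CSA}. The closest statistical work is by Gibbs, Cherian and Cand\`es \cite{GCC}. They showed that the $B_i$ can be read from the dual variables of one fit, which is essentially our Lemma \ref{lem:sign}. They used Gaussian comparison inequalities to prove consistency of leave-one-out coverage when $m$ is proportional to $n$; see also \cite{BMWX}. Duchi \cite{Duchi} and Jung et al.\ \cite{JNRR} bound weighted coverage errors by uniform convergence.

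Our proof combines ideas from three other fields. Lemma \ref{lem:uso} says that the signs form a unique sink orientation of a cube in the sense of Szab\'o and Welzl \cite{SW}. Such orientations are known to arise from complementarity problems and linear programs \cite{StW,GS}. Lemma \ref{lem:prod} is the normalization property of the classical processes of Baumeler and Wolf \cite{BW}. Markov properties and exact identities for one-sided regions, such as convex hulls, are due to Last and Molchanov \cite{LM1,LM2}; compression bounds \cite{CG} are related. A regression surface has data on both sides and is not such a hull. To our knowledge, Theorems \ref{thm:id}--\ref{thm:der} are new.

Three limitations should be stated. For coefficients under an unknown design we do not remove the curvature term, so a growth condition remains there. The exact equalities and the limit theorems are for Bernoulli or Poisson sampling, while at a fixed sample size we prove tail bounds with an additional $\log n$. Simultaneous statements are over finite, though possibly very large, sets of quantile indices and weights.

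{\bf Plan of the paper.} Section \ref{sec:frame} sets out the framework. Section \ref{sec:exact} contains the exact theory, Section \ref{sec:func} the results on functionals, and Section \ref{sec:ex} two examples. Algorithms and proofs are in the appendices.

{\bf Notation.} We write $Ph=\int h\,dP$. If $h$ depends on the sample, the integral is over a new observation and $Ph$ is random. The symbols $\Pr$ and $\E$ refer to the sample, and $\En$ is the sample sum divided by $n$. The standard normal distribution function and density are $\Phi$ and $\varphi$. All objects may depend on $n$.

\section{Convex Regression Framework}\label{sec:frame}

\subsection{Model}
An observation $W$ has law $P$ on a standard Borel space. It contains a covariate $X$ and a real outcome $Y$. Let $F(y|x)$ be the conditional distribution function, $Q(u,x)$ its $u$-quantile, and $U=F(Y|X)$. We use three sampling schemes.
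\begin{itemize}
\item[1.] {\bf Bernoulli sampling.} Points $W_1,\dots,W_N$ are fixed. Point $i$ is sampled if $\xi_i=1$, where the $\xi_i\in\{0,1\}$ are independent.
\item[2.] {\bf Poisson sampling.} The sample is $W_1,\dots,W_N$, i.i.d.\ from $P$, with an independent size $N\sim\text{Poisson}(n)$, $n\ge1$.
\item[3.] {\bf Fixed size.} The sample is $W_1,\dots,W_n$, i.i.d.\ from $P$.
\end{itemize}
With probability tending to one, a sample of fixed size $n$ yields a Poisson sample of mean size $n-n^{2/3}$ when a few observations are discarded at random.

\subsection{Estimator}
For a finite sample $S$, let
\begin{equation}\label{eq:est}
\hat Q_S=\arg\min_{q\in\mathcal Q}\ \sum_{i\in S}\rho\big(Y_i-q(X_i)\big)+\Lambda(q).
\end{equation}
We write $\hat Q$ for the fit on the whole sample. The leading case is the check function $\rho(z)=(u-1\{z<0\})z$ of Koenker and Bassett \cite{KB}. With $\mathcal Q=\{Z'\beta:\beta\in\R^m\}$ and $\Lambda=0$ it gives the \emph{QR-series estimator}.

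\subsection{Main Regularity Conditions}

\noindent\textbf{Condition C.}\emph{
\begin{itemize}
\item[C.1] The function $y\mapsto F(y|x)$ is continuous for every $x$.
\item[C.2] The map $(S,x)\mapsto\hat Q_S(x)$ is measurable, and one of the following holds.
(i) $\mathcal Q$ is a convex set of functions, $\Lambda:\mathcal Q\to\R$ is convex, and $\rho:\R\to\R$ is convex with unique minimizer $0$. None of them depends on the data, and \eqref{eq:est} has exactly one solution for every finite $S$, including the empty one.
(ii) The map is the pointwise limit of a sequence of maps satisfying (i).
\end{itemize}}

We call a map satisfying C.2 a \emph{convex rule}. Case (ii) deals with ties. In a finite-dimensional problem with closed constraints and a lower semicontinuous penalty, the solution of minimal norm is the limit of solutions with a vanishing ridge term. So C.2 covers the QR-series estimator, its lasso and shape-constrained versions, and kernel QR. It also covers their least squares and Huber analogues.

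Points $W_1,\dots,W_N$ are in \emph{general position} if $Y_i\ne\hat Q_S(X_i)$ whenever $S\subset\{1,\dots,N\}$ and $i\notin S$. Under C.1 this holds almost surely for i.i.d.\ points, since $W_i$ is independent of $\hat Q_S$.

\subsection{Additional Notation}
For the realized sample $S$, put
\[
B_i=1\{Y_i<\hat Q_{S\setminus\{i\}}(X_i)\},\qquad \hat B(w)=1\{y<\hat Q(x)\},\qquad \hat u(x)=F(\hat Q(x)|x).
\]
The function $\hat u$ is the true rank of the fit. For a function $g(w,b)$ of an observation and of $b\in\{0,1\}$, write $\hat g(w)=g(w,\hat B(w))$ and $\bar g(w)=\max_b|g(w,b)|$. Under Poisson or fixed-size sampling, the \emph{empirical process at the fit} is
\[
\M(g)=\sum_i g(W_i,B_i)-nP\hat g .
\]

The $B_i$ require little or no refitting. Let $a_i\in\partial\rho(Y_i-\hat Q(X_i))$ be the multipliers in the optimality condition of \eqref{eq:est}. For QR they are the centered regression rank scores \cite{GJ}.

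\begin{lemma}[Leave-one-out signs; compare \cite{GCC}]\label{lem:sign}
Suppose C.2 holds and the points are in general position. If $i\in S$ and $Y_i\neq\hat Q(X_i)$, then $B_i=1\{Y_i<\hat Q(X_i)\}$. Under C.2(i), $a_i\ne0$ and $B_i=1\{a_i<0\}$ for every $i\in S$.
\end{lemma}

In particular, under C.2(i) with a differentiable loss, the $B_i$ are the signs of the ordinary residuals.

\section{Exact Theory for the Score at the Fitted Function}\label{sec:exact}

\subsection{The Identity}
The following theorem is the main result.

\begin{theorem}[Exact identity]\label{thm:id}
Suppose C.2 holds.

(1) Consider Bernoulli sampling from points in general position. If the complex functions $\pi_i(b,\xi)$ satisfy $\E\pi_i(b,\xi_i)=1$ for $b=0,1$, then
\[
\E\prod_{i=1}^N\pi_i(B_i,\xi_i)=1.
\]
In particular, if $\Pr(\xi_i=1)=1/2$ for all $i$, then the variables $1\{B_i=\xi_i\}$ are independent fair coins.

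(2) Consider Poisson sampling and suppose C.1 holds. For every complex function $\gamma(w,b)$ with $P\bar\gamma<\infty$,
\begin{equation}\label{eq:id}
\E\Big[\prod_{i=1}^N\gamma(W_i,B_i)\,\exp\{-nP(\hat\gamma-1)\}\Big]=1.
\end{equation}
\end{theorem}

\begin{remark}[Meaning of the identity]
If $\hat Q$ came from independent data, \eqref{eq:id} would be the formula for the generating functional of a Poisson process. If each $B_i$ depended only on earlier observations, part (1) would hold by the martingale property. Here neither is the case. What remains is that two observations can never flip each other's signs, together with a version of this statement for larger groups (Lemma \ref{lem:uso}). Convexity cannot be dropped; see Section \ref{sub:non}.\qed
\end{remark}

\subsection{A Strong Markov Property}
Let $(W_j')$ be a second Poisson sample, independent of the first and not used for fitting. Exchange the parts of the two samples on one side of the fit:
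\[
\mathcal D_b=\{W_i:B_i=b\}\cup\{W'_j:\hat B(W_j')=1-b\},\qquad b=0,1.
\]

\begin{theorem}[Splicing]\label{thm:splice}
Under Condition C and Poisson sampling, $\mathcal D_0$ and $\mathcal D_1$ are independent Poisson samples from $P$ of mean size $n$. Consequently, for every countable class $\mathcal V$ of integrable functions and every nondecreasing convex $\Psi\ge0$,
\[
\E\Psi\Big(\sup_{v\in\mathcal V}\Big|\sum_iv(W_i)B_i-nP[v\hat B]\Big|\Big)\le
\E\Psi\Big(\sup_{v\in\mathcal V}\Big|\sum_iv(W_i)-nPv\Big|\Big).
\]
\end{theorem}

The right side does not involve the estimator. Any maximal inequality for $\mathcal V$ therefore holds at the fit with the same constants, and the size of $\mathcal Q$ plays no role.

\subsection{Moments, Tails and Normal Approximation}

\begin{theorem}[Dimension-free bounds]\label{thm:mom}
Suppose Condition C holds. Parts (1), (3) and (4) are under Poisson sampling.

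(1) If $g$ is real and $P\bar g^2<\infty$, then $\E\M(g)=0$ and $\E\M(g)^2=n\,\E P\hat g^2$.

(2) If $g$ is real, $\bar g\le c$ and $t\ge1$, then under Poisson or fixed-size sampling,
\[
\Pr\Big(|\M(g)|>2\sqrt{nt\,P\hat g^2}+2ct\Big)\le12ne^{-t}.
\]

(3) Let $g=g_n$ take values in $\R^k$, with $k$ fixed. If $P\bar g^2=O(1)$, $P\bar g^3=o(\sqrt n)$ and $P[\hat g\hat g']\to_P\Gamma$ for a constant matrix $\Gamma$, then $\M(g)/\sqrt n\to_dN(0,\Gamma)$.

(4) If $g(w,b)=(1-2b)v(w)$ and $\sigma^2=Pv^2\in(0,\infty)$, then
\[
\sup_z\Big|\Pr\big(\M(g)\le z\sigma\sqrt n\big)-\Phi(z)\Big|\le3\Big(\frac{P|v|^3}{\sigma^3\sqrt n}\Big)^{1/4}.
\]
\end{theorem}

The bound in part (4) is the same for all convex rules. The rule may be inconsistent or unstable, and it may have no limit of any kind.

\subsection{Pivotal Coupling}
For an index $u\in(0,1)$ and a weight $v(x)$, the pivotal process of \cite{BCCF} is
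\[
\U(u,v)=\frac1{\sqrt n}\sum_iv(X_i)\big(u-1\{U_i\le u\}\big).
\]
Its law given the covariates is known. Define the remainder $r(u,v)$ by
\begin{equation}\label{eq:coup}
\sqrt n\,P[v(\hat u-u)]+\frac1{\sqrt n}\sum_iv(X_i)(u-B_i)=\U(u,v)+r(u,v).
\end{equation}
The first term is a linear functional of the estimation error in the probability scale. The second is observed.

For simultaneous statements, fix $K$ triples, each consisting of an index $u$, a weight $v$ and a convex rule. Given $\delta\in(0,1)$, set
\begin{equation}\label{eq:t}
t=\log(12nK/\delta).
\end{equation}

\begin{theorem}[Pivotal coupling]\label{thm:piv}
Suppose Condition C holds.

(1) Under Poisson sampling, if $Pv^2<\infty$, then $\E\,r(u,v)^2=\E P[v^2|\hat u-u|]$.

(2) Under Poisson or fixed-size sampling, with probability at least $1-\delta$, all $K$ triples satisfy
\begin{equation}\label{eq:rem}
|r(u,v)|\le 2\sqrt{t\,P[v^2|\hat u-u|]}+\frac{2t\|v\|_\infty}{\sqrt n}.
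\end{equation}
\end{theorem}

\begin{remark}[Consistency is necessary and sufficient]
By part (1), the remainder vanishes in mean square if and only if $\hat u$ is consistent for $u$ in the weighted $L^1$ norm. No rate is needed. For one sample quantile, $|\hat u-u|$ is of order $n^{-1/2}$ and we recover the familiar order $n^{-1/4}$ of the Bahadur remainder.

The proof in \cite{BCCF} has three error terms: equicontinuity, interpolation and curvature. Theorem \ref{thm:piv} computes the first exactly and absorbs the second into an observed quantity.\qed
\end{remark}

\section{Linear Functionals}\label{sec:func}

\subsection{Functionals of the Fitted Rank}
Let
\[
\Delta(u,v)=P[v(\hat u-u)],\qquad\hat\Delta(u,v)=\En[v(X_i)(B_i-u)].
\]
If $v$ is a normalized indicator or a kernel, $\Delta$ is the error in the coverage of the fit on a subpopulation. It includes approximation and regularization bias.

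Let $I$ be a finite set of pairs $(u,v)$. For each $u$, let the fit be chosen in any data-dependent way from $L$ convex rules, for example with different numbers of series terms. Use \eqref{eq:t} with $K=L|I|$. Let $k^*$ be the $(1-\alpha)$-quantile of $\max_I|\U(u,v)|$ given the covariates, which can be simulated.

\begin{corollary}[Uniform confidence bands]\label{cor:band}
Suppose Condition C holds and the sample size is fixed.

(1) With probability at least $1-\delta$, for all $(u,v)\in I$,
\[
|\hat\Delta-\Delta|\le2\sqrt{t\,Pv^2/n}+2t\|v\|_\infty/n .
\]

(2) Let $R$ be the maximum over $I$ of the right side of \eqref{eq:rem} for the selected fits. For every $\epsilon>0$,
\[
\Pr\Big(\max_I\sqrt n\,|\hat\Delta-\Delta|\le k^*+\epsilon\Big)\ge1-\alpha-\delta-\Pr(R>\epsilon).
\]
\end{corollary}

Thus pivotal critical values are valid as soon as the selected fits are consistent at a logarithmic rate, for bounded weights and $K$ polynomial in $n$. For the QR-series estimator the observed term in \eqref{eq:coup} is small by construction, which gives the following.

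\begin{corollary}[Calibration of the QR-series estimator]\label{cor:cal}
Suppose C.1 holds. Let $\hat Q$ be the minimal-norm QR-series estimator at index $u$, and let each weight $v$ be in the span of $Z$. Then $|\hat\Delta|\le m\|v\|_\infty/n$ almost surely. At a fixed sample size, with probability at least $1-\delta$, any $K$ prespecified pairs $(u,v)$ satisfy
\[
|\Delta(u,v)|\le2\sqrt{t\,Pv^2/n}+(m+2t)\|v\|_\infty/n .
\]
Under Poisson sampling with $u=1/2$ and $\sigma^2=Pv^2$, if $m\|v\|_\infty=o(\sigma\sqrt n)$, then $2\sqrt n\,\Delta/\sigma\to_dN(0,1)$.
\end{corollary}

The model may be misspecified and no density is required. The bound in \cite{Duchi} is of order $\sqrt{m\log n/n}$ and holds over the whole span at once. For prespecified weights, such as $m$ group indicators, the dimension enters here only through $m/n$.

\subsection{Functionals of the Coefficients}
Suppose that $Y$ has a conditional density $f(y|x)\le\bar f$ that is Lipschitz in $y$ with constant $\bar f'$. Write $Q=Q(u,\cdot)$ and $f_u(x)=f(Q(u,x)|x)$. Suppose that $J=P[f_uZZ']$ is invertible and that $\beta^\circ=J^{-1}P[f_uZQ]$ exists. If the linear model is correct, $\beta^\circ$ is its coefficient vector. For a convex rule of the form $\hat Q=Z'\hat\beta$, define
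\[
\tilde\beta=\hat\beta+J^{-1}\En[Z(X_i)(u-B_i)].
\]

\begin{corollary}[Coupling for coefficients]\label{cor:coef}
Let $v=\ell'J^{-1}Z$ and $e=\hat Q-Q$. On the event \eqref{eq:rem},
\[
\big|\sqrt n\,\ell'(\tilde\beta-\beta^\circ)-\U(u,v)\big|\le2\sqrt{t\bar f\,P[v^2|e|]}+\frac{2t\|v\|_\infty}{\sqrt n}+\frac{\bar f'}2\sqrt n\,P[|v|e^2].
\]
For the QR-series estimator the same bound holds with $\hat\beta$ in place of $\tilde\beta$, after adding $m\|v\|_\infty/\sqrt n$.
\end{corollary}

\begin{remark}[What is left of the growth conditions]
The last term is a Taylor remainder and does not come from reusing the data. As an illustration, take the QR-series estimator with $Pe^2=O_P(m/n)$, $Pv^2=O(1)$ and $K$ polynomial in $n$. The bound then vanishes if $\|v\|_\infty(m+\log^2n)=o(\sqrt n)$. We do not claim that this condition is optimal for every functional.\qed
\end{remark}

\subsection{Average Derivatives in Any Dimension}
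We now turn to a structural parameter for which no growth condition is needed. Let $X\in\R^d$, fix a direction $\ell$, and write $\partial_\ell$ for the derivative along $\ell$. Call a function \emph{regular} if it is locally absolutely continuous on lines parallel to $\ell$.

\medskip\noindent\textbf{Condition D.}\emph{
\begin{itemize}
\item[D.1] The recorded outcome is $Y^0=H(X,\varepsilon)$, where $\varepsilon$ is independent of $X$ and of arbitrary dimension. The function $H(\cdot,\varepsilon)$ is regular and $P|\partial_\ell H|<\infty$.
\item[D.2] A function $v(x)$ is known such that $P[vh]=P[\partial_\ell h]$ for all bounded regular $h(x)$ with $P|\partial_\ell h|<\infty$. Moreover $\sigma^2=Pv^2\in(0,\infty)$ and $P|v|^3=o(\sigma^3\sqrt n)$.
\item[D.3] The fit $\hat Q$ comes from a convex rule, is regular, and has a constant slope $\hat a=\partial_\ell\hat Q$.
\end{itemize}}

Condition D.2 holds with $v(x)=\ell'\Sigma^{-1}x$ if $X\sim N(0,\Sigma)$. It also holds if one regressor is assigned with a known smooth density given the others, with $v$ equal to minus the derivative of the log density, provided the moment condition is met. Condition D.3 covers linear and partially linear fits.

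Choose $\eta>0$, draw independent standard normal variables $G_i$, and fit the rule to $Y_i=Y_i^0+\eta G_i$. Then C.1 holds automatically. Put
\[
\omega=\frac1\eta\varphi\Big(\frac{Y^0-\hat Q(X)}\eta\Big),\qquad \kappa=P\omega,\qquad\theta=\frac{P[\omega\,\partial_\ell H]}{P\omega}.
\]
The parameter $\theta$ is the average structural derivative among units whose outcomes lie within about $\eta$ of the fitted surface. It is a version of the local average structural derivative of Hoderlein and Mammen \cite{HM}, indexed by the fit. If the effect is constant, as in $Y^0=X'\beta+\varepsilon$, then $\theta$ is the nonrandom number $\ell'\beta$.

With $S_i=1-2B_i$ and $c(s)=(s-\hat a)/(\eta\sigma)$, define
\[
\tilde\theta=\hat a+\eta\,\frac{\sum_iv(X_i)S_i}{\sum_iG_iS_i},\qquad
T(s)=\frac{\sum_i\{v(X_i)/\sigma-c(s)G_i\}S_i}{\sqrt{n(1+c(s)^2)}} .
\]

\begin{theorem}[Inference on average derivatives]\label{thm:der}
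Suppose Condition D holds. Parts (1)--(3) are under Poisson sampling.

(1) With no further condition, $\liminf_n\Pr\big(T(\theta)^2\le\chi^2_{2,1-\alpha}\big)\ge1-\alpha$.

(2) If $c(\theta)-c_n\to_P0$ for some nonrandom sequence $c_n$, then $T(\theta)\to_dN(0,1)$.

(3) If $c(\theta)\to_P0$ and $\sqrt n\,\eta\kappa\to_P\infty$, then
\[
\frac{2\kappa\sqrt n}{\sigma}(\tilde\theta-\theta)\to_dN(0,1),\qquad\frac{\sum_iG_iS_i}{2n\eta\kappa}\to_P1 .
\]

(4) Let the sample size be fixed, and take $K$ pairs of a rule and a direction, each with $v(X)$ Gaussian. With probability at least $1-\delta$, all pairs satisfy $|T(\theta)|\le2\sqrt t+\sqrt2\,t/\sqrt n$.
\end{theorem}

Inverting $T$ gives a confidence set of Fieller type \cite{Fieller}. In part (3) the rate is $\sqrt n$ whenever $\sigma/\kappa$ is bounded. In part (4) the rules may be QR at different indices, which gives a band for the effect along the fitted process.

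\begin{remark}[Relation to debiasing]
Integration by parts is the classical device for average derivatives \cite{PSS}. The new step is that it can be applied at a function fitted to the same data. Bellec and Zhang \cite{BZ} and Bellec, Shen and Zhang \cite{BSZ} debias convex estimators under Gaussian designs with known covariance. They use smooth losses, degrees-of-freedom adjustments, a bounded ratio $d/n$ and curvature conditions on the objective. Theorem \ref{thm:der} allows the check loss, every convex penalty, every $d$ and every direction, and it needs no moments of the error. We make no efficiency claim for $\tilde\theta$.\qed
\end{remark}

\section{Examples}\label{sec:ex}

\subsection{A Randomized Experiment}
Each of $N$ units is assigned to treatment or control by a fair coin. Suppose the points $(X_i,Y_i(0))$ are in general position, and fit any convex rule to the controls. By Theorem \ref{thm:id}(1),
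\[
\#\{\text{controls}:B_i=1\}+\#\{\text{treated}:Y_i(0)>\hat Q(X_i)\}\sim\text{Binomial}(N,1/2).
\]
The first count is observed. This gives exact limits for the second, counterfactual count, with no model for the treatment effect. If $Y_i(1)=Y_i(0)+\tau$, the second count is the number of treated residuals above $\tau$. An exact interval for $\tau$ is then formed by two order statistics of those residuals. This extends the control median test \cite{Mat} to arbitrary convex covariate adjustment. Unlike adjustment in the pooled sample \cite{Ros}, it needs only one fit for all $\tau$.

\subsection{A Nonconvex Rule}\label{sub:non}
Let $Y$ be uniform on $[-1/2,1/2]$, and minimize absolute loss over the two constants $\{-1,1\}$ under Poisson sampling. The fit is the sign of $\sum_iY_i$. The event $0<\sum_iY_i<1/4$ has probability of order $n^{-1/2}$. On it $P\hat B=1$, while $B_i=0$ whenever $Y_i>1/4$. So for $g(w,b)=b$ we have $\M(g)\le-n/8$ with probability of order at least $n^{-1/2}$. Hence $\E\M(g)^2$ is of order at least $n^{3/2}$, whereas every convex rule has $\E\M(g)^2\le n$. The theory thus fails for a nonconvex class with two elements and holds for convex classes of any size.

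\appendix

\section{Implementation Algorithms}

\begin{algorithm}[Bands for the fitted rank]
(1) For each index $u$, compute the fit and the signs $B_i$ from Lemma \ref{lem:sign}. Under C.2(ii), refit for interpolated observations if necessary. (2) Compute $\hat\Delta(u,v)$. (3) Simulate $\max_I|\U(u,v)|$ with independent uniform ranks to obtain $k^*$. (4) Report $\hat\Delta\pm(k^*+\epsilon)/\sqrt n$.
\end{algorithm}

\begin{algorithm}[Average derivative]
(1) Add $\eta G_i$ to the outcomes. (2) Fit the rule, and record $\hat a$ and the signs $S_i$. (3) Report $\tilde\theta$ and the set of $s$ for which $|T(s)|$ is below the critical value from Theorem \ref{thm:der}.
\end{algorithm}

\section{The Sign Pattern of a Convex Rule}

Fix points $W_1,\dots,W_N$ in general position. For $S\subset\{1,\dots,N\}$, let
\[
\theta^S=(\hat Q_S(X_i))_{i\le N},\qquad b_i(S)=1\{Y_i<\theta_i^{S\setminus\{i\}}\}.
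\]

We first assume C.2(i) and record two facts. For $\theta\in\R^N$ let
\[
\Omega(\theta)=\inf\{\Lambda(q):q\in\mathcal Q,\ q(X_i)=\theta_i\text{ for all }i\},
\]
with $\inf\emptyset=\infty$. The penalty is bounded below, because the empty sample has a solution. So $\Omega$ is a proper convex function. The vector $\theta^S$ minimizes $\sum_{i\in S}\rho(Y_i-\theta_i)+\Omega(\theta)$, and $\Omega(\theta^S)=\Lambda(\hat Q_S)$.

The loss is finite everywhere, so the sum rule for subdifferentials applies \cite[Theorem 23.8]{Roc}. It gives $a^S\in\partial\Omega(\theta^S)$ with
\[
a_i^S\in\partial\rho(Y_i-\theta_i^S)\ \text{ for }i\in S,\qquad a_i^S=0\ \text{ for }i\notin S.
\]
By monotonicity of $\partial\Omega$ and of $\partial\rho$, for all $S$ and $T$,
\begin{gather}
\sum_{i=1}^N(a_i^S-a_i^T)(\theta_i^S-\theta_i^T)\ge0,\label{eq:mon}\\
(a_i^S-a_i^T)(\theta_i^S-\theta_i^T)\le0\quad\text{for }i\in S\cap T.\label{eq:mon2}
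\end{gather}
Since $0$ is the unique minimizer of $\rho$, every subgradient at $z\ne0$ has the strict sign of $z$.

\begin{proof}[Proof of Lemma \ref{lem:sign}]
Assume C.2(i). Let $i\in S$ and $T=S\setminus\{i\}$. Suppose $a_i^S=0$. Then $Y_i=\theta_i^S$, and $\theta^S$ satisfies the optimality condition for $T$. By uniqueness $\hat Q_S=\hat Q_T$, so $Y_i=\theta_i^T$. This contradicts general position. Hence $a_i^S\ne0$.

By \eqref{eq:mon} and \eqref{eq:mon2}, $a_i^S(\theta_i^S-\theta_i^T)\ge0$. If $a_i^S>0$, then $Y_i\ge\theta_i^S\ge\theta_i^T$, so $b_i(S)=0$. If $a_i^S<0$, then $Y_i\le\theta_i^S\le\theta_i^T$, so $b_i(S)=1$ by general position. This proves the second claim. The first follows because a nonzero residual has the sign of $a_i^S$.

Under C.2(ii), general position and the nonzero residuals involve finitely many strict inequalities. They hold for all approximating rules far enough along the sequence. The first claim therefore passes to the limit.
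\end{proof}

\begin{lemma}[Unique sink property]\label{lem:uso}
Under C.2, if $S\ne T$, then $b_i(S)=b_i(T)$ for some $i\in S\triangle T$.
\end{lemma}

\begin{proof}
As in the last proof, the signs $b_i(S)$ of a limit rule agree with those of some approximating rule. So we may assume C.2(i). Suppose that $b_i(S)\ne b_i(T)$ for all $i\in S\triangle T$.

Take $i\in S\setminus T$. Then $a_i^T=0$ and $b_i(T)=1\{Y_i<\theta_i^T\}$. If $a_i^S>0$, Lemma \ref{lem:sign} gives $b_i(S)=0$, so $b_i(T)=1$ and $\theta_i^S\le Y_i<\theta_i^T$. If $a_i^S<0$, then $b_i(T)=0$ and $\theta_i^S\ge Y_i>\theta_i^T$. In both cases the $i$th term of \eqref{eq:mon} is strictly negative. By symmetry the same holds for $i\in T\setminus S$.

The terms with $i\in S\cap T$ are nonpositive by \eqref{eq:mon2}, and the remaining terms are zero. Since $S\triangle T$ is not empty, this contradicts \eqref{eq:mon}.
\end{proof}

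\begin{lemma}[Product formula]\label{lem:prod}
Suppose C.2 holds. Let the complex numbers $\nu_i(b,\xi)$ satisfy $\nu_i(b,0)+\nu_i(b,1)=1$ for all $i$ and $b$. Then
\[
\sum_{S\subset\{1,\dots,N\}}\ \prod_{i=1}^N\nu_i\big(b_i(S),1\{i\in S\}\big)=1.
\]
\end{lemma}

\begin{proof}
The left side is affine in each of the $2N$ variables $\nu_i(b,1)$ separately. It therefore suffices to treat the case $\nu_i(b,1)=h_i(b)$, where $h_i:\{0,1\}\to\{0,1\}$. In that case the left side is the number $n(h)$ of sets $S$ such that
\[
1\{i\in S\}=h_i(b_i(S))\quad\text{for all }i.
\]
Two distinct solutions $S$ and $T$ would have $b_i(S)\neq b_i(T)$ for every $i\in S\triangle T$. So Lemma \ref{lem:uso} gives $n(h)\le1$.

Now choose $h_1,\dots,h_N$ independently and uniformly among the four possible maps. Each of the $2^N$ sets is a solution with probability $2^{-N}$, so $n(h)$ has mean one. Hence $n(h)=1$ for every $h$.
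\end{proof}

\section{Proofs for Section \ref{sec:exact}}

\begin{proof}[Proof of Theorem \ref{thm:id}]
{\bf Step 1} (Bernoulli sampling). Apply Lemma \ref{lem:prod} with $\nu_i(b,\xi)=\Pr(\xi_i=\xi)\pi_i(b,\xi)$. For the last claim of part (1), fix $c_i\in\{0,1\}$ and let $\pi_i(b,\xi)$ equal $2$ if $1\{b=\xi\}=c_i$ and $0$ otherwise. This shows that each pattern $(c_i)$ has probability $2^{-N}$.

{\bf Step 2} (Bounded $\gamma$). Suppose $|\gamma-1|\le c$. Draw $M\ge n(1+2c)$ i.i.d.\ points from $P$, and sample each with probability $p=n/M$. Given the points, apply part (1) with
\[
\pi_i(b,\xi)=\frac{\gamma(W_i,b)^\xi}{1+p(\gamma(W_i,b)-1)} .
\]
Given the sample $S$ and its values, the unsampled points are i.i.d.\ from $P$, and their signs are $\hat B(W_i)$. Integrating them out gives
\[
1=\E\bigg[\prod_{i\in S}\frac{\gamma(W_i,B_i)}{1+p(\gamma(W_i,B_i)-1)}\ \Big(P\frac1{1+p(\hat\gamma-1)}\Big)^{M-|S|}\bigg].
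\]
Let $M\to\infty$. For a fixed sample of size $k$, the integrand converges to the integrand of \eqref{eq:id}. Since $|1+p(\gamma-1)|^{-1}\le1+2pc\le2$, it is bounded by $(2+2c)^ke^{2nc}$. Also $\Pr(|S|=k)\to e^{-n}n^k/k!$ and $\Pr(|S|=k)\le n^k/k!$. Dominated convergence gives \eqref{eq:id}.

{\bf Step 3} (Integrable $\gamma$). Apply Step 2 to $\gamma1\{\bar\gamma\le j\}$ and let $j\to\infty$. The integrands are dominated by $\prod_i\bar\gamma(W_i)\exp\{n(P\bar\gamma+1)\}$, which has finite expectation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:splice}]
Take measurable $\gamma_0,\gamma_1$ with values in $[0,1]$, and put $\gamma(w,b)=\gamma_b(w)$. Integrating out the second sample gives
\[
\E\prod_{b=0,1}\prod_{w\in\mathcal D_b}\gamma_b(w)=\E\Big[\prod_i\gamma(W_i,B_i)\exp\{nP(\gamma_{1-\hat B}-1)\}\Big].
\]
Pointwise, $\gamma_{1-\hat B}-1=(\gamma_0-1)+(\gamma_1-1)-(\hat\gamma-1)$. By \eqref{eq:id}, the right side equals $\exp\{nP(\gamma_0-1)+nP(\gamma_1-1)\}$. This is the joint generating functional of two independent Poisson samples, and it determines their law.

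Given the first sample, the conditional mean of $\sum_{w\in\mathcal D_1}v(w)-nPv$ is $\sum_iv(W_i)B_i-nP[v\hat B]$. The inequality follows from Jensen's inequality.
\end{proof}

Taking $\gamma=e^{g}$ in \eqref{eq:id} gives, whenever $P\bar g<\infty$ and $P\bar\gamma<\infty$,
\begin{equation}\label{eq:exp}
\E\exp\big\{\M(g)-nP(e^{\hat g}-1-\hat g)\big\}=1 .
\end{equation}
We also use a standard Chernoff calculation \cite[Section 2.4]{BLM}. For $V,c,t>0$,
\begin{equation}\label{eq:ch}
\sup_{0<\lambda<1/c}\Big\{\lambda\big(\sqrt{2Vt}+ct\big)-\frac{\lambda^2V}{2(1-c\lambda)}\Big\}=t .
\end{equation}
Finally, a sample of fixed size is a Poisson sample conditioned on $N=n$, and $\Pr(N=n)\ge1/(e\sqrt n)$. So probability bounds pass to fixed sample size at the cost of a factor $e\sqrt n$.

\begin{proof}[Proof of Theorem \ref{thm:mom}]
(1) Take $\gamma=1+zg$ in \eqref{eq:id}, with complex $|z|\le1$. The integrand is analytic in $z$ and dominated by $\prod_i(1+\bar g(W_i))e^{nP\bar g}$. We may therefore compare Taylor coefficients under the expectation. The coefficient of $z$ is $\M(g)$, and that of $z^2$ is $\{\M(g)^2-\sum_ig(W_i,B_i)^2\}/2$. Both have mean zero. The first fact, applied to $g^2$, gives $\E\sum_ig(W_i,B_i)^2=n\E P\hat g^2$.

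(2) For $0<\lambda<3/c$ we have $e^{\lambda\hat g}-1-\lambda\hat g\le\lambda^2\hat g^2/\{2(1-\lambda c/3)\}$. By \eqref{eq:exp}, Markov's inequality and \eqref{eq:ch}, for each fixed $V>0$,
\[
\Pr\big(|\M(g)|>\sqrt{2Vt}+ct/3,\ nP\hat g^2\le V\big)\le2e^{-t}.
\]
Use this for $V=2^jc^2$, $j=0,\dots,\lceil\log_2n\rceil$. The smallest such $V\ge nP\hat g^2$ is at most $\max(2nP\hat g^2,c^2)$. Also $\sqrt{2t}+t/3\le2t$. This gives the claim under Poisson sampling with probability bound $2(2+\log_2n)e^{-t}$. To conclude, note that $2e\sqrt n(2+\log_2n)\le12n$.

(3) Fix $s\in\R^k$, and let $\Psi=nP(e^{\mathrm i s'\hat g/\sqrt n}-1-\mathrm i s'\hat g/\sqrt n)$. Then $|\Psi|\le\|s\|^2P\bar g^2/2$ is bounded, and $\Psi\to_P-s'\Gamma s/2$ by Taylor's formula. By \eqref{eq:exp}, $\E\exp\{\mathrm i s'\M(g)/\sqrt n-\Psi\}=1$. Therefore
\[
\big|\E e^{\mathrm i s'\M(g)/\sqrt n}-e^{-s'\Gamma s/2}\big|\le\E\big|1-e^{-\Psi-s'\Gamma s/2}\big|\to0 .
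\]

(4) Assume $\sigma=1$ and let $L=P|v|^3/\sqrt n<\infty$. With $\Psi$ as in (3), write $\Psi=-A+\mathrm i D$. Since $|\hat g|=|v|$, the quantity $A=nP\{1-\cos(sv/\sqrt n)\}\ge0$ is not random. Both $|A-s^2/2|$ and $|D|$ are at most $|s|^3L/6$. By \eqref{eq:exp}, $\E e^{\mathrm i s\M(g)/\sqrt n-\mathrm i D}=e^{-A}$. Hence
\[
\big|\E e^{\mathrm i s\M(g)/\sqrt n}-e^{-s^2/2}\big|\le|s|^3L/3 .
\]
Esseen's smoothing inequality \cite[Section XVI.3]{Fel} on $[-\tau,\tau]$ bounds the Kolmogorov distance by
\[
\frac{2L\tau^3}{9\pi}+\frac{24}{\pi\sqrt{2\pi}\,\tau}.
\]
Take $\tau=2L^{-1/4}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:piv}]
Let $g(w,b)=v(x)\big(1\{F(y|x)\le u\}-b\big)$. By C.1, $P\hat g=P[v(u-\hat u)]$. Substituting into \eqref{eq:coup} gives $r(u,v)=\M(g)/\sqrt n$.

Given $X=x$, the events $\{F(Y|x)\le u\}$ and $\{Y<\hat Q(x)\}$ are nested, and their probabilities are $u$ and $\hat u(x)$. So $P\hat g^2=P[v^2|\hat u-u|]$. Also $\bar g\le|v|$. Apply parts (1) and (2) of Theorem \ref{thm:mom}, with a union bound over the $K$ triples.
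\end{proof}

\section{Proofs for Section \ref{sec:func}}

\begin{proof}[Proof of Corollary \ref{cor:band}]
We have $n(\hat\Delta-\Delta)=\M(g)$ for $g=v(b-u)$, and $\bar g\le|v|$. Part (1) follows from Theorem \ref{thm:mom}(2) and a union bound over all candidate rules.

For part (2), \eqref{eq:coup} reads $\sqrt n(\Delta-\hat\Delta)=\U+r$. The bound \eqref{eq:rem} holds for all candidates at once, and so for the selected ones. The process $\U$ does not depend on the rule, and $\Pr(\max_I|\U|\le k^*)\ge1-\alpha$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cal}]
By C.1, the outcomes of any $m+1$ observations almost surely lie outside the column space of their regressors. So at most $m$ observations are interpolated. The optimality condition gives $\sum_ia_iZ(X_i)=0$ with $a_i\in[u-1,u]$. By Lemma \ref{lem:sign}, $a_i=u-B_i$ unless $i$ is interpolated. For $v$ in the span of $Z$,
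\begin{equation}\label{eq:int}
\Big|\sum_iv(X_i)(u-B_i)\Big|=\Big|\sum_iv(X_i)(u-B_i-a_i)\Big|\le m\|v\|_\infty .
\end{equation}
This is the first claim. The second follows from Corollary \ref{cor:band}(1). For the last, note that $2n(\Delta-\hat\Delta)=\M((1-2b)v)$ when $u=1/2$. Apply Theorem \ref{thm:mom}(4) with $P|v|^3\le\|v\|_\infty\sigma^2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:coef}]
Since $F(Q(u,x)|x)=u$, we have $|\hat u-u|\le\bar f|e|$ and $|\hat u-u-f_ue|\le\bar f'e^2/2$. Also $P[vf_ue]=\ell'(\hat\beta-\beta^\circ)$. Substitute these into \eqref{eq:coup} and \eqref{eq:rem}. The last claim follows from \eqref{eq:int}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:der}]
{\bf Step 1} (Population moments). An observation is now $W=(X,Y,G)$. Let $\hat S=1-2\hat B$ and $A=(\hat Q(X)-Y^0)/\eta$, so that $\hat B=1\{G<A\}$. Taking $h=1$ in D.2 gives $Pv=0$. For fixed $\varepsilon$ and a fixed sample, apply D.2 to
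\[
h(x)=\Phi\big((\hat Q(x)-H(x,\varepsilon))/\eta\big),
\]
and then integrate over $\varepsilon$. This gives
\[
P[v\hat S]=-2P[v\Phi(A)]=2P[\omega(\partial_\ell H-\hat a)]=2\kappa(\theta-\hat a).
\]
Integrating over $G$ gives $P[G\hat S]=2P\varphi(A)=2\eta\kappa$. Hence $P[\{v/\sigma-c(\theta)G\}\hat S]=0$.

{\bf Step 2} (Representation). Let $g(w,b)=(1-2b)(v(x)/\sigma,\,G)'$ and $\mathbf e(c)=(1,-c)'/\sqrt{1+c^2}$. By Step 1,
\[
T(\theta)=\mathbf e(c(\theta))'\,\M(g)/\sqrt n .
\]
We have $P[\hat g\hat g']=I_2$ for every sample, and $P\bar g^3=o(\sqrt n)$. Theorem \ref{thm:mom}(3) gives $\M(g)/\sqrt n\to_dN(0,I_2)$.

{\bf Step 3} (Parts (1)--(3)). Part (1) follows from $T(\theta)^2\le\|\M(g)\|^2/n$. The map $\mathbf e$ is Lipschitz, so in part (2) we have $T(\theta)=\mathbf e(c_n)'\M(g)/\sqrt n+o_P(1)$. The claim follows by passing to subsequences along which $\mathbf e(c_n)$ converges. For part (3), $\sum_iG_iS_i=2n\eta\kappa+O_P(\sqrt n)$ and
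\[
\tilde\theta-\theta=\frac{\eta\sigma\sqrt{n(1+c(\theta)^2)}\ T(\theta)}{\sum_iG_iS_i}.
\]
Now use part (2) with $c_n=0$.

{\bf Step 4} (Part (4)). Each coordinate $g_j$ has $|\hat g_j|$ distributed as the absolute value of a standard normal variable. So $P|\hat g_j|^k\le k!/2$ for $k\ge2$, and
\[
P(e^{\lambda\hat g_j}-1-\lambda\hat g_j)\le\frac{\lambda^2}{2(1-|\lambda|)},\qquad|\lambda|<1 .
\]
By \eqref{eq:exp} and \eqref{eq:ch}, at a fixed sample size,
\[
\Pr\big(|\M(g_j)|>\sqrt{2nt}+t\big)\le2e\sqrt n\,e^{-t}.
\]
Take a union bound over the two coordinates and the $K$ pairs, using $4e\sqrt n\le12n$. The claim follows from $|T(\theta)|\le\|\M(g)\|/\sqrt n$.
\end{proof}

\end{document}
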